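\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Jac}{\operatorname{Jac}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}

\title{On the Uniqueness and Classification of Entire Solutions of a Phase Separation System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study solutions of arbitrary polynomial growth of the system
\[
\Delta u=uv^2,\qquad \Delta v=vu^2,\qquad u,v>0\quad\mbox{in }\R^n,
\]
which describes the interface between two Bose-Einstein condensates. In every dimension, we prove that such a solution is determined by the set $\{u>v\}$ and the value of $u+v$ at one point. In particular, the solutions constructed by Berestycki, Terracini, Wang and Wei are unique up to scaling, which answers a question of these authors. In dimension $2$, we prove that every local minimizer of polynomial growth is one-dimensional. Finally, for $n\ge9$ and large $d$, we construct an infinite-dimensional family of solutions asymptotic to one and the same harmonic polynomial of degree $d$. Thus a classification by finitely many parameters is impossible in general.
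\end{abstract}

\section{Introduction and Main Results}

Consider two condensates governed by the Gross-Pitaevskii equations
\[
-\Delta u+\alpha u^3+\Lambda uv^2=\lambda_1u,\qquad -\Delta v+\beta v^3+\Lambda vu^2=\lambda_2v .
\]
When the repulsion $\Lambda$ is large, the components overlap only in a thin layer around the \emph{interface} $\{u=v\}$. Magnifying this layer (see \cite{BLWZ,SZ4}) leads to the system
\begin{equation}\label{main}
\Delta u=uv^2,\qquad \Delta v=vu^2,\qquad u,v>0\quad\mbox{in }\R^n .
\end{equation}
We take $n\geq 2$ and write $U=(u,v)$. The system is invariant under the scaling $U\mapsto\lambda U(\lambda\,\cdot)$, and its energy is
\[
E(U;\Omega)=\int_\Omega|\nabla u|^2+|\nabla v|^2+u^2v^2 .
\]
The growth of a solution is measured by
\[
H(x,r)=\frac1{|\partial B_r|}\int_{\partial B_r(x)}|U|^2,\qquad
N(x,r)=\frac{rE(U;B_r(x))}{\int_{\partial B_r(x)}|U|^2},\qquad L(R)=H(0,R)^{1/2}.
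\]
A solution has polynomial growth exactly when $d=\lim_{r\to\infty}N(0,r)$ is finite. In that case $d$ is a positive integer, which we call the \emph{degree}, and the limits of $U(R\,\cdot)/L(R)$ as $R\to\infty$ have the form $(\Psi^+,\Psi^-)$, with $\Psi$ a homogeneous harmonic polynomial of degree $d$ \cite{BTWW,ST}.

The lowest growth is well understood. There is no solution of growth $|x|^\gamma$ with $\gamma<1$ \cite{NTTV}. On the line there is exactly one solution, up to the invariances of the system \cite{BLWZ,BTWW}. Wang proved that solutions of degree one are one-dimensional, first for local minimizers \cite{W1} and then in general \cite{W2}. Farina \cite{F} and Farina-Soave \cite{FS} reached the same conclusion for polynomial growth, assuming respectively monotonicity in the plane and uniform limits in one direction.

Solutions of higher degree were discovered by Berestycki, Terracini, Wang and Wei. Let $\Phi=\re(z^d)$ and let $T_1,\dots,T_d$ be the reflections in its nodal lines. Theorem 1.3 of \cite{BTWW} gives a solution $U_d=(u,v)$ of degree $d$ in $\R^2$ with
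\begin{equation}\label{Ud}
(u-v)\Phi\ge0,\qquad u\ge\Phi^+,\qquad v\ge\Phi^-,\qquad v=u\circ T_i .
\end{equation}
Soave and Zilio later found equivariant solutions in higher dimensions \cite{SZ3} and solutions of exponential growth \cite{SZ1}. Open problem 3 of \cite{BTWW} asks whether $U_d$ is unique and, beyond that, for a classification of all solutions of degree $d$. We know of no earlier uniqueness theorem in any degree $d\ge2$.

In this paper we address both parts of this problem. Our first result gives a complete invariant, in all dimensions and all degrees.

\begin{thm}\label{thmA}
Let $U=(u,v)$ and $\tilde U=(\tilde u,\tilde v)$ be solutions of \eqref{main} with polynomial growth such that
\[
\{u>v\}=\{\tilde u>\tilde v\}.
\]
Then, after exchanging $U$ and $\tilde U$ if necessary,
\begin{equation}\label{order}
u+v\le\tilde u+\tilde v,\qquad |u-v|\le|\tilde u-\tilde v|\qquad\mbox{in }\R^n .
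\end{equation}
Moreover $U\equiv\tilde U$ if $u+v=\tilde u+\tilde v$ at one point, or if $\tilde L(R_j)/L(R_j)\to1$ along some sequence $R_j\to\infty$.
\end{thm}

Nothing is assumed about the regularity or the symmetry of the interface. The growth condition cannot be dropped. Indeed, the solution modeled on $\cosh x_1\sin x_2$ in \cite{SZ1} is even in $x_1$, and its translates by $\pm e_1$ have the same set $\{u>v\}$ and the same value at the origin. For conical interfaces, however, polynomial growth is automatic.

\begin{thm}\label{thmB}
Let $P$ be a nonconstant homogeneous harmonic polynomial in $\R^n$. Up to scaling, \eqref{main} has at most one solution with $(u-v)P\ge0$. In particular, for every $d\geq1$, the solutions in $\R^2$ with $(u-v)\re(z^d)\ge0$ are exactly the functions $\lambda U_d(\lambda\,\cdot)$, $\lambda>0$.
\end{thm}

This settles the uniqueness of the solutions given by \cite[Theorem 1.3]{BTWW}. The sign condition alone characterizes them, with no hypothesis of growth or symmetry. For the saddle solutions of the Allen-Cahn equation, uniqueness is due to Dang-Fife-Peletier \cite{DFP} and Cabr\'e \cite{Ca}.

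Next we classify the local minimizers in the plane. A solution is a \emph{local minimizer} if $E(U;B_R)\le E(U+\phi;B_R)$ for all $R>0$ and all $\phi\in H^1_0(B_R)^2$. For the limiting problem with the constraint $uv=0$, every pair $(\Psi^+,\Psi^-)$ with $\Psi$ harmonic is minimizing. One might therefore expect local minimizers of every degree. This is not the case.

\begin{thm}\label{thmC}
Every local minimizer of \eqref{main} in $\R^2$ with polynomial growth is one-dimensional. In particular, $U_d$ is not a local minimizer for any $d\ge2$.
\end{thm}

The results of \cite{BTWW,W1} on stable and minimizing solutions assume linear growth. Blow-up limits at singular points of the limiting interface are only known to have polynomial growth \cite{SZ4}, and Theorem \ref{thmC} applies to them.

\begin{coro}\label{coro}
Let $U_\Lambda=(u_\Lambda,v_\Lambda)$ be positive local minimizers of $\int|\nabla u|^2+|\nabla v|^2+\Lambda u^2v^2$ in a domain $\Omega\subset\R^2$. Assume that, as $\Lambda\to\infty$, they converge locally uniformly to $(\Psi^+,\Psi^-)$, where $\Psi\not\equiv0$ is harmonic. Let $x_\Lambda\to x_\infty\in\Omega$ and $u_\Lambda(x_\Lambda)=v_\Lambda(x_\Lambda)=m_\Lambda$. Then a subsequence of
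\[
m_\Lambda^{-1}\,U_\Lambda\big(x_\Lambda+m_\Lambda^{-1}\Lambda^{-1/2}x\big)
\]
converges in $C^2_{loc}(\R^2)$ to a one-dimensional solution of \eqref{main}.
\end{coro}

Thus, in any compact set, the interface of a minimizer has no crossing point for large $\Lambda$, even if the nodal set of $\Psi$ has one.

Harmonic polynomials of degree at most $d$ form a finite-dimensional space. It is then natural to hope that the set $\{u>v\}$ in Theorem \ref{thmA} can be replaced by finitely many coefficients at infinity, as happens for $d=1$. Our last result shows that this is false.

\begin{thm}\label{thmD}
There is $d_0$ such that the following holds for $d\ge d_0$ and $n\ge9$. There is an injective map $h\mapsto U^h$ from a ball of an infinite-dimensional Banach space into the set of solutions of \eqref{main}, continuous for locally uniform convergence, such that
\begin{equation}\label{close}
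\frac1{|B_R|}\int_{B_R}|U^h(x)-U_d(x_1,x_2)|^2\,dx\le \frac{C}{R^2}\qquad\mbox{for }R\ge1 .
\end{equation}
In particular, every $U^h$ has degree $d$ and the same blow-down limit as $U_d$.
\end{thm}

By invariance of domain, no finite set of continuous parameters can distinguish these solutions.

The proof of Theorem \ref{thmA} starts from the observation that, once the sign of $u-v$ is fixed, the energy is convex in the variables $(u+v)^2$ and $(u-v)^2$. We exploit this through an identity of the type used by Brezis-Oswald \cite{BO} for scalar equations. The main difficulty is at infinity, where we know no rate of convergence to the blow-down limit. We overcome it by a truncation argument in the manner of De Giorgi, in which the level changes from one dyadic scale to the next.

For Theorem \ref{thmC}, we use the Hopf differential to find a complex polynomial $f$ with $u-v\approx\re f$. We then cut the plane and glue it back conformally, so as to move the interface away from the branch points of $f$. This lowers the interaction energy by much more than it costs. The construction is reminiscent of Osserman's argument against branch points of area minimizing discs \cite{O}.

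For Theorem \ref{thmD}, we show that $U_d$ is unstable for large $d$, and we let the unstable mode oscillate in additional variables. The idea of producing new solutions in this way goes back to Dancer \cite{D}. Small solutions of nonlinear Helmholtz equations were parametrized by Herglotz waves in \cite{G,M}. Here the coefficients of the equation are unbounded, and the key point is a trilinear estimate along the interface.

Our results do not amount to a list of all solutions of degree $d$. We leave the following questions open.

\medskip\noindent{\bf Open problem 1.} Which sets occur as $\{u>v\}$? In the plane, do the solutions of degree $d$ form a manifold of dimension $2d+1$?

\medskip\noindent{\bf Open problem 2.} Does Theorem \ref{thmC} hold for stable solutions? Our competitor is not a small perturbation. If the instability in Lemma \ref{instab} holds for every $d\ge2$, then so does Theorem \ref{thmD}.

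\medskip\noindent{\bf Open problem 3.} What is the lowest dimension in which Theorem \ref{thmD} holds? The value $9$ comes from the method.

\section{Preliminary estimates}

Throughout the paper we write
\[
s=u+v,\qquad w=u-v,\qquad V=uv,
\]
so that
\begin{equation}\label{sw}
\Delta s=Vs,\qquad \Delta w=-Vw,\qquad 4V=s^2-w^2 .
\end{equation}
Solutions are real analytic. By the Keller-Osserman theorem, $\Delta u=u^3$ has no positive entire solution, so $w\not\equiv0$. By the strong maximum principle, $w$ changes sign near each of its zeros. The positive constants $c,C$ may depend on the solution. We use the following known results.

\begin{itemize}
\item[(K1)] \cite[Section 5]{BTWW}. For a solution in $B_{r_2}(x)$, the function $N(x,\cdot)$ is nondecreasing, and for $r_1<r_2$
\[
(r_2/r_1)^{2N(x,r_1)}\le \frac{H(x,r_2)}{H(x,r_1)}\le e^{N(x,r_2)}(r_2/r_1)^{2N(x,r_2)} .
\]
Since $|U|^2$ is subharmonic, a solution of degree $d$ therefore satisfies $N(x,r)\le d$ for all $x,r$. It also satisfies $L(2R)\le CL(R)$ and $R^{d-o(1)}\le L(R)\le CR^d$ as $R\to\infty$.
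\item[(K2)] \cite[Theorem 1.4]{BTWW}, \cite{ST}. If $U$ has degree $d$, every sequence $R_j\to\infty$ has a subsequence along which $U(R_j\cdot)/L(R_j)\to(\Psi^+,\Psi^-)$ locally uniformly, with $\Psi$ a homogeneous harmonic polynomial of degree $d$.
\item[(K3)] \cite{SZ2}. In every dimension, uniformly bounded positive solutions of $\Delta u=\Lambda uv^2$, $\Delta v=\Lambda vu^2$ are locally Lipschitz, uniformly in $\Lambda$.
\item[(K4)] \cite{W2,BLWZ}. A solution with at most linear growth depends on one variable only, and $u'>0>v'$ for a suitable orientation of this variable.
\end{itemize}
We also use a standard consequence of the maximum principle:
\begin{equation}\label{exp}
u\ge M\ \mbox{ in }B_r(x)\quad\Longrightarrow\quad v(x)\le Ce^{-cMr}\sup_{B_r(x)}v .
\end{equation}

\begin{lem}\label{size}
Let $U$ have polynomial growth and let $L=L(R)$. For large $R$,
\[
s\le CL,\qquad|\nabla U|\le CL/R,\qquad \min(u,v)\le C(L/R)^{1/2}\qquad\mbox{in }B_R,
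\]
and $\int_{B_R}V^2\le C(LR)^{-1/2}L^2R^{n-2}$.
\end{lem}

\begin{proof}
The first two bounds follow from subharmonicity, (K1) and (K3). Choose $A=CL/R$ so that $|\nabla U|\le A$ and $s\le AR$ in $B_{2R}$. For $x\in B_R$, put $\mu=\min(u,v)(x)$ and $r=\mu/(2A)\le R$. Then $\Delta u\ge\mu^3/8$ in $B_r(x)$, and the divergence theorem gives $\mu^3r\le8nA$. Hence $\mu^4\le16nA^2$. Finally, $V^2\le\min(u,v)\Delta s$ and $\int_{B_R}\Delta s\le CAR^{n-1}$.
\end{proof}

\begin{lem}\label{local}
Let $U$ have degree $d$. There is $c_0>0$ such that the balls $D_x=B_{c_0/s(x)}(x)$ have the following properties.
\begin{enumerate}
\item[(a)] In $D_x$, the ratios $u/u(x)$ and $v/v(x)$ lie in $[\frac12,2]$.
\item[(b)] For every $\kappa>0$ there is $\delta\in(0,\frac12)$ such that $|\{|w|<\delta s\}\cap2D_x|\le\kappa|D_x|$ for all $x$. Here $2D_x$ is the concentric ball of double radius.
\item[(c)] For large $R$, $\inf_{B_R}s^{d+1}\ge cL(R)R^{-d}$. In particular $R\inf_{B_R}s\to\infty$.
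\end{enumerate}
\end{lem}

\begin{proof}
Define $\rho=\rho(x)$ by $\rho^2H(x,\rho)=1$. The solutions $\rho U(x+\rho\,\cdot)$ satisfy $H(0,1)=1$ and $H(0,r)\le e^dr^{2d}$ for $r\ge1$. Hence they form a precompact family in $C^2_{loc}(\R^n)$. Each element of its closure is a nonzero, nonnegative entire solution. For such a solution $s>0$ and $w\not\equiv0$, so $\{w=0\}$ has measure zero by analyticity. By compactness, $c\le\rho(x)s(x)\le C$. The Harnack inequality and gradient estimates, applied to each rescaled equation, give (a). If (b) failed, some limit would have $|\{w=0\}|>0$.

For $x\in B_R$, subharmonicity gives $L(R)^2\le CH(x,4R)$. Thus $\rho\le4R$ if $R$ is large, and $L(R)^2\le C\rho^{-2}(R/\rho)^{2d}$ by (K1). This is (c).
\end{proof}

\section{Uniqueness: Proof of Theorems \ref{thmA} and \ref{thmB}}

Both theorems rest on the following comparison principle.

\begin{prop}\label{comp}
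Let $U$ and $\tilde U$ be solutions of \eqref{main} with $\{w=0\}=\{\tilde w=0\}$. Assume that $U$ has polynomial growth and that
\[
\liminf_{R\to\infty}\frac1{L(R)^2|B_R|}\int_{B_R}\big[(s-\tilde s)^+\big]^2+\big[(|w|-|\tilde w|)^+\big]^2=0 .
\]
Then $s\le\tilde s$ and $|w|\le|\tilde w|$ in $\R^n$.
\end{prop}

For $t\in[0,\frac12]$ we put $\lambda=1-t$ and
\[
\sigma_t=(\lambda s-\tilde s)^+,\quad \omega_t=(\lambda|w|-|\tilde w|)^+,\quad
m(t,R)=\Big(\frac1{L(R)^2|B_R|}\int_{B_R}\sigma_t^2+\omega_t^2\Big)^{1/2}.
\]
These quantities are nonincreasing in $t$. We omit the index $t$ when it is fixed. Let also
\[
A_s=(\lambda^2s^2-\tilde s^2)^+\le2s\sigma,\qquad A_w=(\lambda^2w^2-\tilde w^2)^+\le2s\omega .
\]
By \eqref{sw},
\begin{equation}\label{VV}
V-\tilde V=\tfrac14(\lambda^2s^2-\tilde s^2)-\tfrac14(\lambda^2w^2-\tilde w^2)+(1-\lambda^2)V,\qquad 0\le1-\lambda^2\le2t .
\end{equation}

\begin{lem}\label{cacc}
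For every $\eta\in C_0^\infty(\R^n)$,
\begin{equation}\label{energy}
\int|\nabla(\eta\sigma)|^2+\eta^2(A_s-A_w)^2\le C\int(\sigma^2+\omega^2)|\nabla\eta|^2+Ct^2\int\eta^2V^2 .
\end{equation}
Moreover, in the sense of distributions,
\begin{equation}\label{subsol}
\Delta(\sigma+\omega)\ge-s^2(\sigma+\omega)-ts^3 .
\end{equation}
\end{lem}

\begin{proof}
Let $f\geq0$ and $g>0$ be continuous, and smooth near $\{f\ge g\}$. With $F=(f^2-g^2)^+$, a direct computation gives
\[
\operatorname{div}\Big(F\nabla\log\frac fg\Big)=F\Big(\frac{\Delta f}f-\frac{\Delta g}g\Big)+(f^2+g^2)\Big|\nabla\log\frac fg\Big|^2\mathbf 1_{\{f>g\}} .
\]
Multiply by $\eta^2$ and integrate by parts. Since $F^2\le2(f^2+g^2)[(f-g)^+]^2$, Young's inequality yields
\[
\int\eta^2F\Big(\frac{\Delta f}f-\frac{\Delta g}g\Big)+\frac12\int_{\{f>g\}}\eta^2f^2\Big|\nabla\log\frac fg\Big|^2\le4\int[(f-g)^+]^2|\nabla\eta|^2 .
\]
We apply this to $(f,g)=(\lambda s,\tilde s)$ and to $(f,g)=(\lambda|w|,|\tilde w|+\varepsilon)$. The second choice is allowed because neither $w$ nor $\tilde w$ vanishes on $\{f\ge g\}$. For this choice we drop the gradient term on the left and let $\varepsilon\to0$ by dominated convergence. Adding the two inequalities, we get
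\[
\int\eta^2(A_s-A_w)(V-\tilde V)+\frac12\int\eta^2\tilde s^2|\nabla(\sigma/\tilde s)|^2\le4\int(\sigma^2+\omega^2)|\nabla\eta|^2 .
\]
By \eqref{VV} and the inequality $(a^+-b^+)(a-b)\ge(a^+-b^+)^2$,
\[
(A_s-A_w)(V-\tilde V)\ge\tfrac18(A_s-A_w)^2-8t^2V^2 .
\]
Also $\int\tilde s^2|\nabla(\eta\sigma/\tilde s)|^2=\int|\nabla(\eta\sigma)|^2+\tilde V\eta^2\sigma^2$. This proves \eqref{energy}.

In $\{\sigma>0\}$ we have $\tilde s\le s$ and $V-\tilde V\ge-A_w/4$. Hence
\[
\Delta\sigma=V\sigma+(V-\tilde V)\tilde s\ge-\tfrac12s^2\omega .
\]
In $\{\omega>0\}$ we have $w\tilde w\neq0$, $|\tilde w|\le s$ and $V-\tilde V\le A_s/4+2tV$. Hence
\[
\Delta\omega=-V\omega-(V-\tilde V)|\tilde w|\ge-\tfrac14s^2\omega-\tfrac12s^2\sigma-\tfrac12ts^3 .
\]
The functions $\sigma,\omega$ are continuous and nonnegative, and the lower bounds are nonpositive. So both inequalities hold in $\R^n$ in the sense of distributions, and \eqref{subsol} follows.
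\end{proof}

Estimate \eqref{energy} does not control $\nabla\omega$. In the next lemma we bound $\omega$ by $\sigma$ away from the interface, and we use \eqref{subsol} near it.

\begin{lem}\label{decay}
There are $\nu,R_0,C_1>0$ with the following property. If $t\in[0,\frac12]$, $R\ge R_0$ and $|\{\sigma_t>0\}\cap B_{2R}|\le\nu|B_{2R}|$, then
\[
m(t,R)\le\tfrac12m(t,2R)+C_1tR^{-1/4}.
\]
\end{lem}

\begin{proof}
Put $I=\int_{B_{2R}}\sigma^2+\omega^2$ and $I'=t^2R^2\int_{B_{2R}}V^2$. Take a standard cut-off function between $B_R$ and $B_{2R}$ in \eqref{energy}. Together with the Faber-Krahn inequality, this gives
\begin{equation}\label{d1}
\int_{B_R}\sigma^2\le C\nu^{2/n}(I+I'),\qquad R^2\int_{B_R}(A_s-A_w)^2\le C(I+I') .
\end{equation}
Given $\kappa>0$, take $\delta$ from Lemma \ref{local}(b) and set $Z=\{|w|<\delta s\}$. Outside $Z$,
\begin{equation}\label{d2}
\omega\le\frac{A_w}{\lambda|w|}\le\frac C\delta\Big(\sigma+\frac{|A_s-A_w|}s\Big).
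\end{equation}
By \eqref{subsol}, Lemma \ref{local}(a) and the local maximum principle for subsolutions,
\[
\omega(x)^2\le\frac C{|D_x|}\int_{D_x}(\sigma^2+\omega^2)+Ct^2s(x)^2 .
\]
We integrate this over $x\in Z\cap B_R$. For large $R$, Lemma \ref{local}(c) gives $D_x\subset B_{2R}$ and $Rs(x)\ge1$. If $y\in D_x$, then $x\in2D_y$ and $|D_x|\ge2^{-n}|D_y|$. Moreover $V\ge\frac3{16}s^2$ in $Z$, so $s^2\le CR^2V^2$ in $Z\cap B_R$. By Fubini's theorem,
\begin{equation}\label{d3}
\int_{Z\cap B_R}\omega^2\le C\kappa I+CI' .
\end{equation}
Combining \eqref{d1}--\eqref{d3}, we obtain
\[
\int_{B_R}\sigma^2+\omega^2\le C\Big[\kappa+\delta^{-2}\nu^{2/n}+\delta^{-2}\big(R\inf_{B_R}s\big)^{-2}\Big]I+C\delta^{-2}I' ,
\]
with $C$ independent of $\kappa,\delta,\nu,t,R$. The bracket becomes as small as we wish if we choose first $\kappa$, then $\nu$, and then $R_0$. We conclude because $L(2R)\le CL(R)$ and, by Lemma \ref{size}, $I'\le Ct^2R^{-1/2}L(R)^2R^n$.
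\end{proof}

\begin{proof}[Proof of Proposition \ref{comp}]
{\bf Step 1.} We show that a small increase of $t$ ensures the hypothesis of Lemma \ref{decay}. The polynomials $\Psi$ in (K2) vanish on sets of measure zero. Hence, by compactness, there is $a>0$ such that
\[
|\{s<aL(R)\}\cap B_R|\le\tfrac\nu2|B_R|\qquad\mbox{for }R\ge R_0,
\]
after increasing $R_0$. Let $K=a^{-1}(2/\nu)^{1/2}$ and suppose that $t'=t+Km(t,R)\le\frac12$. On the set $\{\sigma_{t'}>0,\ s\ge aL(R)\}$ we have $\sigma_t>Ka\,m(t,R)L(R)$. By Chebyshev's inequality,
\begin{equation}\label{thin}
|\{\sigma_{t'}>0\}\cap B_R|\le\nu|B_R| .
\end{equation}

\noindent{\bf Step 2.} We now iterate from infinity inwards. Fix any $\bar R\ge R_0$ so large that
\[
C_1\sum_{i\ge0}(2^i\bar R)^{-1/4}\le\frac1{4K}.
\]
Take $R>\bar R$ with $m_0:=m(0,R)\le1/(8K)$. As long as $r_j:=2^{-j}R\ge\bar R$, define
\[
t_0=0,\qquad m_j=m(t_j,r_j),\qquad t_{j+1}=t_j+Km_j .
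\]
We claim that $t_{j+1}\le4Km_0\le\frac12$. This is clear for $j=0$. Assume $t_j\le4Km_0$. By \eqref{thin} and Lemma \ref{decay},
\[
m_i\le\tfrac12m_{i-1}+4Km_0\,C_1r_i^{-1/4}\qquad\mbox{for }1\le i\le j .
\]
Summing gives $\sum_{i=0}^jm_i\le2m_0+\frac12\sum_{i=0}^jm_i$. Thus $\sum_{i=0}^jm_i\le4m_0$, which proves the claim.

For the last index $j$ we have $\bar R\le r_j<2\bar R$ and $m_j\le4m_0$. Therefore
\[
\int_{B_{\bar R}}\sigma_t^2+\omega_t^2\le C(\bar R)\,m_0^2\qquad\mbox{for }t=4Km_0 .
\]
By hypothesis, $m_0$ can be taken arbitrarily small. Hence $\sigma_0=\omega_0=0$ in $B_{\bar R}$, and $\bar R$ is arbitrarily large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The zero set of $w$ is the boundary of $\{w>0\}$. So $w$ and $\tilde w$ have the same zeros and the same sign. Take any sequence $R_j\to\infty$. Along a subsequence, both blow-downs converge, to polynomials $\Psi$ and $\tilde\Psi$, and $\tilde L(R_j)/L(R_j)\to\ell\in[0,\infty]$. After exchanging the solutions we may assume $\ell\ge1$.

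We have $\Psi\tilde\Psi\ge0$. Hence $\Psi$ and $\tilde\Psi$ are not orthogonal on the sphere, and they have the same degree. They also have the same zero set, since each changes sign near its zeros. On a nodal domain in the sphere both are first Dirichlet eigenfunctions, so they are proportional. By the normalization, $\Psi=\tilde\Psi$. It follows that $(s-\tilde s)^+$ and $(|w|-|\tilde w|)^+$ are $o(L(R_j))$ in $B_{R_j}$, and Proposition \ref{comp} gives \eqref{order}. If $\ell=1$, the reverse inequalities hold as well, and $U\equiv\tilde U$.

Finally, \eqref{order} and \eqref{sw} imply
\[
\Delta(\tilde s-s)=\tilde V(\tilde s-s)+s(\tilde V-V)\le\big[\tilde V+\tfrac14s(s+\tilde s)\big](\tilde s-s).
\]
If $s=\tilde s$ at one point, the strong maximum principle gives $s\equiv\tilde s$. Then $V\equiv\tilde V$ and $|w|\equiv|\tilde w|$ by \eqref{sw}, so $U\equiv\tilde U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
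Let $wP\ge0$ and $d=\deg P$. Both $w$ and $P$ change sign near their zeros, so $\{w>0\}=\{P>0\}$. By scaling we can arrange $s(0)=1$. In view of Theorem \ref{thmA}, it is enough to show that $U$ has polynomial growth.

Since $P\Delta w=-VwP\le0$, Green's formula shows that $r^{1-n-2d}\int_{\partial B_r}wP$ is nonincreasing. Hence $\int_{B_R}|wP|\le CR^{n+2d}$ for $R\ge1$. Fix $p\in(0,1)$ so small that $|P|^{-p/(1-p)}$ is integrable in $B_2$. By H\"older's inequality, the solution $\hat U=RU(R\,\cdot)$ satisfies
\[
\|\hat w\|_{L^p(B_2)}\le C\int_{B_2}|\hat wP|\le CR^{d+1}.
\]
Let $\mu=\min(\hat u,\hat v)$ and $M(r)=\sup_{B_r}\hat s$. Take $1\le r<r'\le2$ and $r''=(r+r')/2$. Testing $2\mu^3\le\Delta\hat s$ with a cut-off function gives $\int_{B_{r''}}\mu^3\le C(r'-r)^{-2}M(r')$. Now apply the $L^p$ mean value inequality to the subharmonic function $\hat s=|\hat w|+2\mu$. For some $k=k(n,p)$, we obtain
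\[
M(r)\le\frac{C}{(r'-r)^k}\big(R^{d+1}+M(r')^{1/3}\big)\le\frac12M(r')+\frac{CR^{d+1}}{(r'-r)^{3k/2}} .
\]
The standard iteration lemma gives $M(1)\le CR^{d+1}$, that is, $\sup_{B_R}s\le CR^d$.
\end{proof}

\section{Minimizers in the plane: Proof of Theorem \ref{thmC}}

By (K4), it suffices to show that a solution $U$ of degree $d\ge2$ in $\R^2=\C$ is not a local minimizer. Define
\[
a=\limsup_{r\to\infty}\frac{\log\int_{B_r}V^2}{\log r}.
\]
By Lemma \ref{size}, $a\le(3d-1)/2<2d$. We first describe $U$ away from its interface.

\begin{lem}\label{asym}
We have $a\ge1$. After a rotation and a scaling, $R^{-d}U(R\,\cdot)\to(\Phi^+,\Phi^-)$ locally uniformly. Let $b\in(\max(a,d),2d)$ be a non-integer. Then there is a monic complex polynomial $f$ of degree $d$ with the following property. With $h=\re f$, in every cone $\{|\Phi|\ge\tau|z|^d\}$, $\tau>0$, we have for large $|z|$
\begin{equation}\label{wh}
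|w-h|+|z||\nabla(w-h)|\le C_\tau|z|^{b-d},
\end{equation}
and the smaller component of $U$ and its gradient are $O(e^{-|z|})$.
\end{lem}

\begin{proof}
The Hopf differential $\mathcal H=4(u_z^2+v_z^2)$ satisfies $\mathcal H_{\bar z}=(V^2)_z$. Let $k\ge1$ be the integer with $k+1<b<k+2$, and put
\[
I(z)=-\frac1\pi\,\mathrm{p.v.}\int_\C\Big[\frac1{(z-y)^2}-\mathbf 1_{\{|y|>1\}}\sum_{j=0}^{k-1}\frac{(j+1)z^j}{y^{j+2}}\Big]V(y)^2\,dy .
\]
The bracket is $O(|z|^k|y|^{-k-2})$ for $|y|>\max(1,2|z|)$, and $\int_{B_r}V^2\le Cr^b$ for $r\ge1$. So the integral converges, $I_{\bar z}=(V^2)_z$, and a dyadic decomposition gives
\begin{equation}\label{Iz}
|I(z)|\le C_\varepsilon|z|^{b-2}+C|z|\sup_{B_{\varepsilon|z|}(z)}|\nabla V^2|\qquad(|z|\ge2,\ 0<\varepsilon<\tfrac12).
\end{equation}
Thus $q=\mathcal H-I$ is an entire function of polynomial growth, that is, a polynomial.

Consider a sequence $R_j$ as in (K2), with $L_j=L(R_j)$ and limit $\Psi=\re(\gamma z^d)$, $|\gamma|=\sqrt2$. Let $K$ be a compact subset of $\{\Psi\ne0\}$. By \eqref{exp} and elliptic estimates, the smaller component and its gradient are $O(e^{-cR_jL_j})$ near $R_jK$, and the blow-down converges in $C^1(K)$. Since $R_j^b/L_j^2\to0$, \eqref{Iz} gives
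\[
R_j^2L_j^{-2}q(R_jz)\to4\Psi_z^2=d^2\gamma^2z^{2d-2}\qquad\mbox{on }K .
\]
Hence $q$ has degree $2d-2$, and its leading coefficient $q_0$ satisfies $q_0R_j^{2d}/L_j^2\to d^2\gamma^2$. It follows that $L(R)/R^d$ has a positive limit and that $\gamma$ is determined up to sign. The set of blow-down limits is connected, so it is a single point. We can therefore normalize as stated, and then $q_0=d^2$.

Near infinity, write $\sqrt q=f'(z)+O(|z|^{-1})$ with $f$ monic of degree $d$. In the given cone the smaller component and its gradient are $O(e^{-|z|})$, as we have just seen. There
\[
4w_z^2=\mathcal H-8u_zv_z=q+O(|z|^{b-2}),\qquad 2w_z=(d+o(1))z^{d-1}.
\]
Hence $2w_z-f'=O(|z|^{b-d-1})$. Integration along rays gives \eqref{wh}.

Finally, Lemma \ref{local}(c) now yields $\inf s>0$. Every large circle $\partial B_r$ contains a point $x$ with $u(x)=v(x)$. By Lemma \ref{local}(a), $\int_{\partial B_r\cap D_x}V^2\ge cs(x)^3\ge c$. Thus $a\ge1$.
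\end{proof}

Since $0<a<2d$, we can and do choose $b$ in Lemma \ref{asym} so that
\begin{equation}\label{ab}
2(b-d)<a .
\end{equation}
We use $\zeta=\zeta_1+i\zeta_2=f(z)$ as a local conformal coordinate, so that $h=\zeta_1$. Let $t\in\R$, and suppose that the segment $[\zeta,\zeta+t]$ contains no critical value of $f$. Denote by $z_t$ the endpoint of its lift starting at $z$. The map $z\mapsto z_t$ is conformal, with Jacobian
\[
J(z,t)=|f'(z)|^2/|f'(z_t)|^2 .
\]
The key fact is that, on average over $\pm t$, it contracts area along the interface.

\begin{lem}\label{jac}
There are $\tau\in(0,1)$ and $M,c_1>0$ with the following property. All critical values of $f$ lie in $\{|\zeta|<M/2\}$, and if $\zeta=f(z)$ belongs to $\mathcal K=\{|\zeta_1|\le\tau|\zeta_2|,\ |\zeta|\ge6M\}$, then
\[
J(z,t)+J(z,-t)-2\le-c_1\min\{1,t^2/|\zeta|^2\}\qquad\mbox{for all }t\in\R.
\]
\end{lem}

\begin{proof}
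Let $\alpha=1-1/d>0$. Near infinity, $|f'|=d|f|^\alpha|(f^{1/d})'|$, where $(f^{1/d})'$ is holomorphic and tends to $1$. By the Cauchy estimates, as $\tau\to0$ and $M\to\infty$, the functions $t\mapsto J(z,t|\zeta|)$ converge to $(1+t^2)^{-\alpha}$, uniformly in $z$. The convergence holds in $C^2([-1,1])$ and uniformly on $\R$. The limit has negative second derivative at $0$, and it stays below a constant less than $1$ outside any neighborhood of $0$. Since $J(z,0)=1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Suppose that $U$ is a local minimizer. For a locally Lipschitz pair $U'=(u',v')$, set
\[
e(U')=|\nabla(u'-v'-h)|^2+2\nabla u'\cdot\nabla v'+(u'v')^2 .
\]
The energy density equals $e(U')+2\nabla h\cdot\nabla(u'-v')-|\nabla h|^2$. Since $h$ is harmonic, the difference of the energies of two pairs which agree outside a compact set is the integral of the difference of their densities $e$. Note that $e$ vanishes almost everywhere for each pair $((h-t)^+,(h-t)^-)$, $t\in\R$. Below, energies are computed in a ball containing all the modifications. We take a large parameter $\lambda\ge6M$, and constants are independent of $\lambda$.

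\medskip\noindent{\bf Step 1.} We separate the two components along a slit. Let
\[
\Sigma=\{|\zeta_1|\le2\lambda,\ |\zeta_2|\le M\}.
\]
Choose a Lipschitz function $0\le\eta(\zeta)\le1$ which equals $1$ on $\Sigma$, is supported in $\{|\zeta|\le6M\}\cup\{|\zeta_2|\le|\zeta_1|\le4\lambda\}$, and satisfies $|\nabla\eta|\le C/(1+|\zeta|)$. Put
\[
\hat U=(1-\eta\circ f)\,U+(\eta\circ f)\,(h^+,h^-),\qquad \hat V=\hat u\hat v .
\]
Outside a fixed ball, the support of $\eta\circ f$ lies in a cone of Lemma \ref{asym}, and it is contained in $\{|z|\le C\lambda^{1/d}\}$. There $|e(U)|+|e(\hat U)|\le C|z|^{2(b-d-1)}$. Hence
\begin{equation}\label{cost}
E(\hat U)-E(U)\le C\lambda^{2(b-d)/d}.
\end{equation}
Moreover $\hat V=V$ on $f^{-1}(\mathcal K)$, while $V^2+\hat V^2\le Ce^{-|z|}$ outside this set.

\medskip\noindent{\bf Step 2.} We move the interface by $\pm\lambda$ in the variable $\zeta_1$. Let $R\gg\lambda$. Take a smooth function $0\le\chi(\zeta)\le1$ which equals $1$ for $|\zeta|\le R$, vanishes for $|\zeta|\ge R^2$, and satisfies $|\nabla\chi|\le2/(|\zeta|\log R)$. The maps $\Gamma_\pm(\zeta)=\zeta\pm\lambda\chi(\zeta)$ are diffeomorphisms of $\C$. If $\zeta$ is not in the interior of $\Sigma$, the segment $[\zeta,\Gamma_\pm(\zeta)]$ avoids the critical values. Lifting these segments, we obtain diffeomorphisms
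\[
G_\pm:\ \Omega:=\C\setminus f^{-1}(\Sigma)\longrightarrow\Omega_\pm:=\C\setminus f^{-1}(\Sigma\pm\lambda),\qquad f\circ G_\pm=\Gamma_\pm\circ f .
\]
They are smooth up to the boundary and equal to the identity near infinity. Define
\[
U_\pm=\begin{cases}\hat U\circ G_\pm^{-1}&\mbox{in }\Omega_\pm,\\ \big((h\mp\lambda)^+,(h\mp\lambda)^-\big)&\mbox{in }\C\setminus\Omega_\pm .\end{cases}
\]
The two expressions agree on $\partial\Omega_\pm$. So $U_\pm$ is locally Lipschitz, and it equals $U$ near infinity. We have $e(U_\pm)=0$ outside $\Omega_\pm$ and $e(\hat U)=0$ outside $\Omega$.

\medskip\noindent{\bf Step 3.} We compute $E(U_+)+E(U_-)-2E(\hat U)$ by pulling back to $\Omega$. Observe that
\[
(u_\pm-v_\pm-h)\circ G_\pm=\hat u-\hat v-h\mp\lambda\,\chi\circ f .
\]
Consider first the two gradient terms of $e$. In $\{|f|<R\}$ their integral is unchanged, because $G_\pm$ is conformal there. In $\{|f|\ge R\}$ we have $\hat U=U$. In the coordinate $\zeta$, the pulled-back density is $F(\pm\lambda\nabla\chi)$, where
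\[
F(\xi)=\mathbf A(\xi)\big(\nabla(w-h)-\xi\big)\cdot\big(\nabla(w-h)-\xi\big)+2\mathbf A(\xi)\nabla u\cdot\nabla v .
\]
Here $\mathbf A(\xi)=(\det D)\,D^{-1}D^{-T}$ with $D=\mathrm{Id}+e_1\otimes\xi$. By Lemma \ref{size}, $|\nabla_\zeta U|=|\nabla_zU|/|f'|\le C$. Hence $|F(\xi)+F(-\xi)-2F(0)|\le C|\xi|^2$ for small $\xi$. The gradient terms therefore contribute at most
\[
C\lambda^2\int|\nabla\chi|^2\le C\lambda^2/\log R .
\]

The last term of $e$ contributes
\[
\int_\Omega\hat V^2\,(\Jac G_++\Jac G_--2),\qquad \Jac G_\pm=(1\pm\lambda\partial_1\chi)\,J(z,\pm\lambda\chi).
\]
We split this integral into three parts.

(i) In $\{|f|\ge R\}$ we have $|\partial_t^kJ|\le C|f|^{-k}$ for $k=0,1,2$ and $|t|\le\lambda$. The terms of first order cancel, and this part is at most $C\lambda^2\int_{\{|f|\ge R\}}V^2|z|^{-2d}$. It tends to $0$ as $R\to\infty$, because $a<2d$.

(ii) In $\{|f|<R\}\setminus f^{-1}(\mathcal K)$ we have $\hat V^2\le C\exp(-c|\zeta|^{1/d})$. Cover the $\zeta$-plane by a grid of unit squares $S$. The integral of $\Jac G_\pm$ over the portion of this region lying above $S$ is at most the area of $f^{-1}(S\pm\lambda)$. This area is bounded by a constant, since $|f'|\ge1$ outside a ball. Summing over $S$, we see that this part is at most $C$.

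(iii) By Lemma \ref{jac}, the integral over $\{|f|<R\}\cap f^{-1}(\mathcal K)$ is at most
\[
-c_1\int_{\{|f|\le\lambda\}\cap f^{-1}(\mathcal K)}V^2\le C-c_1\int_{\{|f|\le\lambda\}}V^2 .
\]

By minimality, $E(U_+)+E(U_-)\ge2E(U)$. Using \eqref{cost} and letting $R\to\infty$ with $\lambda$ fixed, we arrive at
\[
\int_{\{|f|\le\lambda\}}V^2\le C\lambda^{2(b-d)/d}\qquad\mbox{for all large }\lambda .
\]
This means that $a\le2(b-d)$, which contradicts \eqref{ab}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
The pairs $W_\Lambda=\sqrt\Lambda\,U_\Lambda$ solve the equations in \eqref{main} in $\Omega$. Let $H$ and $N$ refer to $W_\Lambda$, and fix a small $r_0>0$. Since $\Psi\not\equiv0$, we have $H(x_\Lambda,r_0)\ge c\Lambda$. Testing the inequality $\Delta|W_\Lambda|^2\ge2(|\nabla W_\Lambda|^2+\Lambda^2u_\Lambda^2v_\Lambda^2)$ with a cut-off function gives $N(x_\Lambda,r_0)\le C$. Define $\rho_\Lambda$ by $\rho_\Lambda^2H(x_\Lambda,\rho_\Lambda)=1$. By (K1), $\rho_\Lambda\to0$, and a subsequence of $\rho_\Lambda W_\Lambda(x_\Lambda+\rho_\Lambda\,\cdot)$ converges in $C^2_{loc}$ to a nonzero, nonnegative entire solution of polynomial growth. Its components agree at the origin, so both are positive, and $\sqrt\Lambda\rho_\Lambda m_\Lambda$ has a positive limit. Minimality passes to the limit, and Theorem \ref{thmC} applies.
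\end{proof}

\section{Infinite-dimensional families: Proof of Theorem \ref{thmD}}

In this section $U=U_d$, and $(r,\theta)$ are polar coordinates in $\R^2$. By \cite[Corollary 1.5]{BTWW}, $R^{-d}U(R\,\cdot)$ converges to a positive multiple of $(\Phi^+,\Phi^-)$. For $\phi=(\varphi,\psi)$, the linearized operator and its quadratic form are
\begin{align*}
\mathcal L\phi&=(-\Delta\varphi+v^2\varphi+2V\psi,\ -\Delta\psi+u^2\psi+2V\varphi),\\
Q(\phi)&=Q_0(\phi)+4\int V\varphi\psi,\qquad Q_0(\phi)=\int|\nabla\phi|^2+v^2\varphi^2+u^2\psi^2 .
\end{align*}
We call $\phi$ \emph{invariant} if it is unchanged by the rotation of angle $2\pi/d$, and we put $\phi^\sharp=(\psi\circ T_1,\varphi\circ T_1)$. By \eqref{Ud}, $U$ is invariant and $U^\sharp=U$.

\begin{lem}\label{instab}
(a) If $\phi\in C_0^\infty(\R^2)^2$ is invariant and $\phi^\sharp=\phi$, then $Q(\phi)\ge0$.

(b) There is $d_0\ge2$ such that, for $d\ge d_0$, we have $Q(\eta,-\eta)<0$ for some radial $\eta\in C_0^\infty(\R^2)$.
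\end{lem}

\begin{proof}
(a) With $\sigma=\varphi+\psi$ and $\omega=\varphi-\psi$,
\[
2Q(\phi)=\int|\nabla\sigma|^2+V\sigma^2+2(v\varphi+u\psi)^2+\int|\nabla\omega|^2-V\omega^2 .
\]
The function $\omega$ vanishes on $\{\Phi=0\}$. In each complementary sector, $|w|$ is a positive solution of $\Delta|w|+V|w|=0$. So the last integral is nonnegative.

(b) The assertion is invariant under scaling. Given $M>0$, rescale $U_d$ so that $\max_{\overline B_1}s=2M$. The function $g_d=(2M-s)^+$ satisfies $0\le g_d\le2M$ and $\Delta g_d\ge-2M^3$ in $\R^2$. So it is bounded in $H^1(B_2)$, uniformly in $d$. Since $s$ is subharmonic and invariant, $g_d$ vanishes at $d$ equally spaced points on each circle of radius $r\ge1$. By the Poincar\'e inequality on arcs, $g_d\to0$ in $L^2(B_2\setminus B_1)$ as $d\to\infty$.

In $B_1$ the solutions are precompact in $C^2_{loc}$, and $u=v$ on $d$ equally spaced lines. Thus $u$ and $v$ converge locally uniformly in $B_1$ to the unique solution $y_M$ of
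\[
\Delta y=y^3,\qquad y-M\in H^1_0(B_1).
\]
Consequently $Q(\eta,-\eta)\to2\int|\nabla\eta|^2-y_M^2\eta^2$ for $\eta\in C_0^\infty(B_1)$. The function $y_M$ is radial. As $M\to\infty$, $M^{-1}y_M(1-t/M)$ converges to the bounded solution of $Y''=Y^3$ on $(0,\infty)$ with $Y(0)=1$, namely $Y=\sqrt2/(t+\sqrt2)$. The best constant in Hardy's inequality is $\frac14<2$, so $\int(\eta_0')^2-Y^2\eta_0^2<0$ for some $\eta_0\in C_0^\infty(0,\infty)$. Take $\eta=\eta_0(M(1-r))$, with first $M$ and then $d$ large.
\end{proof}

From now on $d\ge d_0$ is fixed. Far from the origin, we control $Q$ by means of the solution $\partial_\theta U$ of $\mathcal L\phi=0$. Put
\[
p=r^{-d}|\partial_\theta u|,\qquad q=r^{-d}|\partial_\theta v|,\qquad k=r^{(d-1)/2}.
\]
Let $\mathcal S$ be one of the $2d$ components of $\{|\cos d\theta|<\frac12,\ r>r_0\}$. In $\mathcal S$ we use orthonormal coordinates in which the nodal ray is $\{x_1=0,\ x_2>0\}$ and $\Phi$ has the sign of $x_1$. We set $t=kx_1$, so that $\Phi$ is comparable to $kt$.

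\begin{lem}\label{point}
We have $\partial_\theta u\,\partial_\theta v<0$ in $\mathcal S$. If $r_0$ is large, then in $\mathcal S\cap\{t\ge-1\}$
\begin{equation}\label{pq}
c\le p\le C,\qquad ck\le u\le Ck(2+t),\qquad v+kq\le Cke^{-ct}.
\end{equation}
The same bounds hold after exchanging $(u,p,t)$ with $(v,q,-t)$.
\end{lem}

\begin{proof}
In \cite[Sections 4 and 5]{BTWW}, a solution satisfying \eqref{Ud} is obtained as a limit of arbitrary minimizers of $E(\cdot\,;B_R)$ under the constraints \eqref{Ud}, with boundary values $(\Phi^+,\Phi^-)$. Given such a minimizer, replace $u$ on each circle by its $2\pi/d$-periodic rearrangement which is even in $\theta$ and nonincreasing on $(0,\pi/d)$. Replace $v$ by the opposite rearrangement. The constraints and the boundary values are preserved. The energy does not increase, by the P\'olya-Szeg\H{o} and Hardy-Littlewood inequalities. So some solution satisfying \eqref{Ud} is even in $\theta$ and has $\partial_\theta u\le0\le\partial_\theta v$ for $0<\theta<\pi/d$. By Theorem \ref{thmB}, $U$ has these properties too. The inequalities are strict by the strong maximum principle, applied to $\mathcal L\partial_\theta U=0$. This proves the first assertion.

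By Lemma \ref{size}, $|\nabla U|\le Ck^2$ and $\min(u,v)\le Ck$. As $u=v$ on the ray, this gives the upper bounds for $p$ and $u$, and the last bound in \eqref{pq} for $|t|\le1$. If $t\ge1$, then $u\ge\Phi\ge ckt$ and $v\le Ck$ in $B_{x_1/2}(x)$. So \eqref{exp} and gradient estimates give the last bound.

It remains to show that $p$ and $u/k$ cannot tend to $0$ along a sequence of points $x\in\mathcal S$ with $r\to\infty$ and $t\ge-1$. Up to a subsequence, there are three cases.

If $t$ is bounded, the functions $k^{-1}U((0,x_2)+y/k)$ converge in $C^2_{loc}$ to a Lipschitz solution with $u\ge cy_1^+$, $v\ge cy_1^-$, and $u=v$ on $\{y_1=0\}$. By (K4) it depends only on $y_1$, with $u,u'>0$.

If $t\to\infty$ and $x_1/r\to0$, consider $u((0,x_2)+x_1y)/(k^2x_1)$. By the upper bounds, these functions converge, in $C^1_{loc}(\{y_1>0\})$ and locally uniformly up to the boundary, to a harmonic function which vanishes on $\{y_1=0\}$ and is at least $cy_1$. This limit is a positive multiple of $y_1$.

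If $x_1/r\ge c$, we use the $C^1$ convergence of $R^{-d}u(R\,\cdot)$ to a multiple of $\Phi$ in $\{\Phi>0\}$.

In each case $p$ and $u/k$ are bounded away from zero.
\end{proof}

We now add a periodic variable $\tau$ and work on $\mathcal C=\R^2\times(\R/2\pi\ell\mathbb Z)$, where $\ell>0$ is fixed. The forms $Q$ and $Q_0$ are defined on $\mathcal C$ by the same formulas, with the gradient taken in all three variables.

\begin{lem}\label{form}
There is $C_0$ such that, for smooth compactly supported $\phi$ on $\R^2$ or on $\mathcal C$,
\begin{equation}\label{semi}
Q(\phi)\ge-C_0\int\frac{|\phi|^2}{1+r^2}.
\end{equation}
The norm $\|\phi\|^2=Q(\phi)+(C_0+1)\int|\phi|^2$ controls the $L^4$ norm, and the $H^1$ norm on compact sets. Moreover, for $\phi_i=(\varphi_i,\psi_i)$,
\begin{equation}\label{tri}
\int u|\psi_1\psi_2\varphi_3|+v|\varphi_1\varphi_2\psi_3|\le C\|\phi_1\|\|\phi_2\|\|\phi_3\| .
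\end{equation}
\end{lem}

\begin{proof}
{\bf Step 1.} Suppose that $\phi=(ap,-bq)$ is supported over $\mathcal S$. Since $r^d(p,-q)=\pm\partial_\theta U$ there, integration by parts gives
\begin{equation}\label{gs}
Q(\phi)=\int p^2\Big|\nabla a-\frac{d}{r}\,a\nabla r\Big|^2+q^2\Big|\nabla b-\frac{d}r\,b\nabla r\Big|^2+2Vpq(a-b)^2\ge0 .
\end{equation}
Choose smooth functions $\chi_0,\dots,\chi_{2d}$ on $\R^2$ with $\sum\chi_i^2=1$ and $|\nabla\chi_i|\le C/(1+r)$. We take $\chi_1,\dots,\chi_{2d}$ supported in the sets $\mathcal S$, and $\chi_0$ supported in $B_{2r_0}\cup\{|\cos d\theta|\ge\frac14\}$, where $V$ decays exponentially. From the identity $\sum Q(\chi_i\phi)=Q(\phi)+\int\sum|\nabla\chi_i|^2|\phi|^2$ we get, for every $\phi$,
\begin{equation}\label{ims}
Q_0(\chi_0\phi)+\sum_{i\ge1}Q(\chi_i\phi)\le Q(\phi)+C_0\int\frac{|\phi|^2}{1+r^2}.
\end{equation}
This proves \eqref{semi}.

\medskip\noindent{\bf Step 2.} We claim that every $\phi$ can be written as
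\begin{equation}\label{dec}
\phi=g\,(p,-q)+\phi^\flat,\qquad \|g\|_{H^1}^2+\|\phi^\flat\|_{L^2}^2+Q_0(\phi^\flat)\le C\|\phi\|^2,
\end{equation}
with $g$ supported over the sets $\mathcal S$. Write $\phi=\sum\chi_i(\chi_i\phi)$. By \eqref{ims}, it is enough to prove \eqref{dec} for $\phi=(ap,-bq)$ as in Step 1.

Let $0\le\vartheta(t)\le1$ be a smooth function equal to $0$ for $t\le-1$ and to $1$ for $t\ge1$. Put $g=\vartheta a+(1-\vartheta)b$. By Lemma \ref{point}, $p\ge c$ where $\vartheta\ne0$, and $q\ge c$ where $\vartheta\ne1$. In the layer $|t|\le1$ we also have $|\nabla\vartheta|^2\le Ck^2\le CVpq$. Hence \eqref{gs} gives $\|g\|_{H^1}\le C\|\phi\|$. Using \eqref{gs} with $a=b=g$, we get $\|g(p,-q)\|\le C\|g\|_{H^1}$, and so $\|\phi^\flat\|\le C\|\phi\|$. Finally,
\[
\phi^\flat=(a-b)\big((1-\vartheta)p,\ \vartheta q\big),\qquad \int V|\varphi^\flat\psi^\flat|\le\int Vpq(a-b)^2\le Q(\phi).
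\]
This bounds $Q_0(\phi^\flat)$ and proves the claim.

\medskip\noindent{\bf Step 3.} By \eqref{dec}, $\|\phi\|$ controls the local $H^1$ norms. Also $|\phi|\le CG$, where $G=|g|+|\phi^\flat|$ satisfies $\|G\|_{H^1}\le C\|\phi\|$. The $L^4$ bound follows from the Sobolev inequality. With the obvious notation,
\[
\int u|\psi_1\psi_2\varphi_3|\le C\|u\psi_1^\flat\|_{L^2}\|G_2\|_{L^4}\|G_3\|_{L^4}+C\sum_{\mathcal S}\int_{\mathcal S}uq\,G_1G_2G_3 ,
\]
where on $\mathcal C$ we integrate in $\tau$ as well. The first term is controlled by \eqref{dec}. By Lemma \ref{point}, $uq\le Cke^{-c|t|}$ in $\mathcal S$. So the integral of $uq$ in $x_1$ across $\mathcal S$ is bounded, uniformly in $x_2$. Since $\sup_{x_1}G^3\le3\int G^2|\partial_1G|\,dx_1$, we obtain
\[
\int_{\mathcal S}uq\,G^3\le C\int G^2|\nabla G|\le C\|G\|_{H^1}^3 .
\]
H\"older's inequality now gives the bound for the first term in \eqref{tri}. The second is symmetric.
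\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
It suffices to treat $n=9$, since we can add mute variables. We write points of $\R^9$ as $(z,\tau,y)\in\R^2\times\R\times\R^6$.

\medskip\noindent{\bf Step 1.} We describe the spectrum on $\mathcal C$. Realize $\mathcal L$ by its Friedrichs extension in $L^2(\R^2)^2$. By Lemma \ref{form}, the right side of \eqref{semi} is a compact quadratic form on the form domain. So the essential spectrum of $\mathcal L$ lies in $[0,\infty)$.

Let $\mathcal D$ be the completion, for the norm $\|\cdot\|$, of the invariant test functions on $\mathcal C$ which satisfy
\begin{equation}\label{twist}
\phi(\cdot,\tau+\pi\ell)=\phi(\cdot,\tau)^\sharp .
\end{equation}
Let $\mathcal A=\mathcal L-\partial_\tau^2$ be the self-adjoint operator with form domain $\mathcal D$. For $\phi=\sum_j\phi_je^{ij\tau/\ell}$, condition \eqref{twist} means $\phi_j^\sharp=(-1)^j\phi_j$, and $\mathcal A$ acts on $\phi_j$ as $\mathcal L+j^2/\ell^2$. For even $j$ this operator is nonnegative, by Lemma \ref{instab}(a). For odd $j$ it has finitely many negative eigenvalues, and none if $|j|$ is large. Thus the negative spectral subspace of $\mathcal A$ has finite dimension. It is nontrivial if we fix $\ell$ large, as Lemma \ref{instab}(b) and the test function $(\eta,-\eta)\cos(\tau/\ell)$ show. Choose $\phi_*\ne0$ with $\mathcal A\phi_*=-\mu\phi_*$ and $\mu>0$.

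\medskip\noindent{\bf Step 2.} The pair $U+\phi$ solves the equations in \eqref{main} if and only if
\begin{equation}\label{pert}
(-\Delta_y+\mathcal A)\phi=\mathcal N(\phi):=-\big(u\psi^2+2v\varphi\psi+\varphi\psi^2,\ v\varphi^2+2u\varphi\psi+\varphi^2\psi\big).
\end{equation}
By Lemma \ref{form}, $\mathcal N$ is the sum of a bounded quadratic map and a bounded cubic map from $\mathcal D$ to its dual $\mathcal D'$. Set
\[
X=W^{3,3}(\R^6;\mathcal D),\qquad Y=W^{3,3}(\R^6;\mathcal D')\cap W^{3,3/2}(\R^6;\mathcal D').
\]
For $\phi\in X$, the Sobolev inequalities give $\phi\in L^\infty$, $\nabla_y\phi\in L^m$ for $3\le m<\infty$, and $\nabla_y^2\phi\in L^6$, all with values in $\mathcal D$. By the Leibniz rule and H\"older's inequality,
\begin{equation}\label{lip}
\|\mathcal N(\phi)-\mathcal N(\phi')\|_Y\le C(\|\phi\|_X+\|\phi'\|_X)\|\phi-\phi'\|_X
\end{equation}
in the unit ball of $X$.

We claim that $-\Delta_y+\mathcal A$ has a bounded right inverse $\mathcal G:Y\to X$. On the negative spectral subspace we have finitely many scalar operators $-\Delta_y-\mu_i$ with $\mu_i>0$. By the theorem of Kenig-Ruiz-Sogge \cite{KRS}, the resolvents $(-\Delta_y-\mu_i-i\varepsilon)^{-1}$ are bounded from $L^{3/2}(\R^6)$ to $L^3(\R^6)$, uniformly in $\varepsilon>0$. The real part of their limit as $\varepsilon\to0$ is a right inverse which commutes with derivatives.

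On the complementary subspace $\mathcal A\ge0$, and we use the Fourier multiplier
\[
(|\xi|^2+\mathcal A)^{-1}=\Big[\frac{\mathcal A}{|\xi|^2+\mathcal A}+\frac1{|\xi|^2}\,\frac{|\xi|^2}{|\xi|^2+\mathcal A}\Big](1+\mathcal A)^{-1}.
\]
The last factor maps $\mathcal D'$ to $\mathcal D$. By the spectral theorem, the derivatives of order $j$ in $\xi$ of the two operator-valued fractions have norm at most $C_j|\xi|^{-j}$. The Mikhlin theorem for Hilbert space valued functions \cite[Theorem 6.1.6]{BL} shows that they define bounded operators on $L^m(\R^6;\mathcal D)$ for $1<m<\infty$. The multiplier $|\xi|^{-2}$ maps $L^{3/2}$ to $L^3$, by the Hardy-Littlewood-Sobolev inequality. This proves the claim.

\medskip\noindent{\bf Step 3.} Consider the Banach space
\[
\mathcal W=\{h\in W^{3,3}(\R^6):\ \Delta h+\mu h=0\}.
\]
It contains the Herglotz waves $\re\int_{S^5}e^{i\sqrt\mu\,y\cdot\xi}g(\xi)\,d\xi$ with $g$ smooth, because these and their derivatives are $O(|y|^{-5/2})$. So $\mathcal W$ has infinite dimension. By \eqref{lip} and the contraction principle, for every small $h\in\mathcal W$ there is a unique small solution $\phi^h\in X$ of
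\[
\phi=h(y)\phi_*+\mathcal G\mathcal N(\phi).
\]
The map $h\mapsto\phi^h$ is Lipschitz. It is injective, because the equation expresses $h$ in terms of $\phi^h$. The function $\phi^h$ satisfies \eqref{pert} against invariant test functions obeying \eqref{twist}. Both sides of \eqref{pert} have these symmetries. Averaging over the finite group which they generate, we see that \eqref{pert} holds in the sense of distributions.

Put $U^h=(u^h,v^h)=U+\phi^h$, extended periodically in $\tau$. Then $U^h\in L^4_{loc}(\R^9)$, and it solves the two equations in \eqref{main}. By Kato's inequality, $(u^h)^\pm$ and $(v^h)^\pm$ are subharmonic. So $U^h$ is locally bounded, and hence smooth. Since $\sup_y\int_{\mathcal C}|\phi^h|^2\le C$, we have $\int_{B_R}|\phi^h|^2\le CR^7$ for $R\geq1$, which is \eqref{close}. The subharmonic functions $(u^h)^-$ and $(v^h)^-$ are bounded by $|\phi^h|$, so they vanish by the mean value inequality. By \eqref{close} neither component is identically zero, and the strong maximum principle gives $u^h,v^h>0$.

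Subharmonicity and \eqref{close} also give $|U^h(x)|\le C(1+|x|)^d$, uniformly in $h$. It follows that $U^h$ has degree $d$ and the same blow-down limit as $U_d$. By elliptic estimates, the continuity of $h\mapsto U^h$ in $L^2_{loc}$ implies its continuity for locally uniform convergence.
\end{proof}

\end{document}
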